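\documentclass[11pt,letterpaper]{article}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{optimization}[theorem]{Optimization}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\agree}{agree}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\title{The Johnson Bound with Hints is Exponentially Tight\\ for Linear Codes}
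\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kopparty and Sha showed that known codewords near a received word (``hints'') push the list-decoding radius around that word past the Johnson radius, to the optimum of a convex program. Just beyond this radius they found codes with exponentially large lists, but those codes are nonlinear. For linear codes only superpolynomial lists were known, even with no hints.

We determine the threshold for linear codes over every finite field, for every distance, every received word, and up to linearly many hints. It is the optimum of the same program applied to the linear span of the hints, and just beyond it there are \emph{linear} codes with lists of size $\exp(\Omega(n))$. In particular, linear codes can have exponentially many codewords in a ball whose radius exceeds the classical Johnson radius by an arbitrarily small constant.

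The main tool is a family of codes of positive rate over $\F_Q$, built from torsion points of Drinfeld modules, whose coordinatewise powers keep large distance up to exponent $Q^{1-o(1)}$. The usual analysis of algebraic-geometry codes stops at $\sqrt Q$. The same family gives, for every $t$, asymptotically good binary codes with asymptotically good $t$-th powers, answering a question of Randriambololona.
\end{abstract}

\section{Introduction}

This paper asks whether linearity improves the list-decoding guarantee that a code inherits from its distance and from known nearby codewords. We find that it helps in exactly one way: linear combinations of known codewords are again known codewords. Once these are accounted for, linear codes pass from small lists to exponentially large lists at the same radius as arbitrary codes do.

Let $C\subseteq\F_q^n$ have relative distance $\delta<1-1/q$. The Johnson bound~\cite{Joh62} says that a Hamming ball of relative radius $J_q(\delta)-\epsilon$ holds only a constant number of codewords, where
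\[
 J_q(\delta)=\Big(1-\frac1q\Big)\Big(1-\sqrt{1-\frac{q\delta}{q-1}}\Big).
\]
Kopparty and Sha~\cite{KS26} recently sharpened this for a received word $r$ that comes with \emph{hints}, meaning codewords $h_1,\dots,h_m\in C$ whose position relative to $r$ is known. Their radius is given by a convex program. They also proved that it is optimal: slightly beyond it, some code containing the hints has exponentially many codewords near $r$.

That code, like the folklore example for the ordinary Johnson bound, consists of independent random words near $r$. The span of exponentially many such words has no useful distance, so the argument says nothing about linear codes. The linear case has a history of its own. Following work of Guruswami, H\aa stad, Sudan and Zuckerman~\cite{GHSZ02}, Guruswami~\cite{Gur02} constructed binary linear codes with superpolynomial lists just past the Johnson radius under a number-theoretic conjecture, and Guruswami and Shparlinski~\cite{GS03} removed the conjecture. Exponential lists have been obtained from algebraic-geometry codes, but at larger radii. Ashikhmin, Barg and Vl\u adu\c t~\cite{ABV01} found them at radius $\delta$, and Dumer, Micciancio and Sudan~\cite{DMS03} at a constant factor below $\delta$. As~\cite{KS26} points out, the known codes with exponential lists just past the Johnson radius are all nonlinear.

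Recent work on Reed--Solomon codes does not change this. Building on~\cite{BKR10}, Alrabiah, Goyal and Guruswami~\cite{AGG26} found lists of size $n^{\Omega(\log n)}$ just past the Johnson radius, in small characteristic and at special rates (see also~\cite{Zhu26}). Over prime fields, Reed--Solomon codes have polynomial lists all the way to capacity~\cite{BCPZZ26,Jer26,HKS26}.

We close the gap between linear and nonlinear codes over each fixed field.
\begin{itemize}
 \item For every $q$, every distance, every received word and every set of up to $\Omega(n)$ hints, we find the exact list-decoding threshold for $\F_q$-linear codes, and we construct linear codes with exponential lists just beyond it.
 \item With no hints, with one hint, or in the limit of large fields, this threshold is the one in~\cite{KS26}. With several hints over a small field it can be strictly better.
 \item For every $q$ and $t$, we construct asymptotically good $\F_q$-linear codes whose $t$-th coordinatewise powers are asymptotically good.
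\end{itemize}

For a concrete case, take binary codes of distance $0.48$, whose Johnson radius is $0.4$. Balls of radius $0.399$ contain $O(1)$ codewords. We show that a ball of radius $0.401$ can contain $2^{\Omega(n)}$ codewords of a linear code, even of one that meets the Gilbert--Varshamov bound.

\subsection{Results}

As in~\cite{KS26}, we measure closeness by agreement. We write $\agree(x,y)$ for one minus the relative Hamming distance, and say that a code has \emph{maximum agreement} $\alpha$ if its relative distance is at least $1-\alpha$. For a received word $r$ and a set of hints $H$, let $\beta^*(\alpha,r,H)$ be the optimum of the Kopparty--Sha program, which we recall as Optimization~\ref{opt}. A linear code contains the span of its hints, so we take $H$ to be a subspace.

\textbf{Theorem 1.} (Theorem~\ref{thm:main}, restated)
{\em Let $q$ be a prime power, $1/q<\alpha<1$ and $0<\epsilon<1/2$. There is $c>0$ for which the following holds for all $n\ge 1/c$. Let $r\in\F_q^n$, let $H\subseteq\F_q^n$ be a subspace of maximum agreement $\alpha$ and dimension at most $cn$, and put $\beta^*=\beta^*(\alpha,r,H)$.

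In every code $C\supseteq H$ of maximum agreement $\alpha$, only $O_{q,\alpha}(1/\epsilon)$ codewords outside $H$ have agreement at least $\beta^*+\epsilon$ with $r$.

Conversely, there is a {\bf linear} code $C\supseteq H$ of maximum agreement $\alpha$ in which at least $q^{cn}$ codewords outside $H$ have agreement at least $\beta^*-\epsilon$ with $r$.}

The first half is the bound of~\cite{KS26}, applied to the whole span. Our contribution is the converse. To our knowledge it is new even without hints, where it reads as follows.

\textbf{Theorem 2.} (Corollary~\ref{cor:johnson}, restated)
{\em Let $q$ be a prime power, $0<\delta<1-1/q$ and $\epsilon>0$. For all large $n$, some linear code in $\F_q^n$ of relative distance at least $\delta$ has $\exp(\Omega(n))$ codewords in a ball of relative radius $J_q(\delta)+\epsilon$.}

Corollaries~\ref{cor:one} and~\ref{cor:large} give the same conclusion for the single-hint and large-alphabet thresholds of~\cite{KS26}. The constant $c$ is at least $\exp(-O_{q,\alpha}(\log^4(1/\epsilon)))$. It depends on $q$, so our results do not cover fields whose size is comparable to $n$.

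The proof rests on codes that behave well under multiplication. Let $C^{*t}$ be the span of all coordinatewise products of $t$ codewords of $C$. Randriambololona~\cite{Ran13} constructed asymptotically good binary codes with good squares, and asked about cubes and higher powers~\cite{Ran13,Ran15}. Our codes answer this as well.

\textbf{Theorem 3.} (Theorem~\ref{thm:powers}, restated)
{\em For every prime power $q$ and every $t\ge1$, there are arbitrarily long $\F_q$-linear codes $C$ such that the rate of $C$ and the relative distance of $C^{*t}$ are both $\Omega_{q,t}(1)$.}

\subsection{Proof Overview}

A solution of the convex program is a distribution $p_i$ on $\F_q$ for each coordinate $i$. The lower bound in~\cite{KS26} samples words with these symbol frequencies. We need exponentially many such words inside a space of dimension $O(n)$, and we must control every linear combination of them. We do this by concatenation. The list is indexed by an outer code $A\subseteq\F_Q^N$, where $Q=q^s$ is a constant. Each symbol of the word indexed by $a\in A$ has the form $P(a_j)$, where $j$ is a random position and $P\colon\F_q^s\to\F_q$ is a random polynomial of degree at most $D$.

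\subsubsection{The inner code}
At position $j$, a linear combination of list words is a linear functional $\Lambda_j$ on polynomials of degree at most $D$. We need $P(x)$ to have distribution close to $p_i$, while $\Lambda_j(P)$ is either distributed like $P(x)$ or takes no value with probability much above $\|p_i\|_2^2$.

We take $P$ to be a random function of a few random affine forms, plus a noise term that vanishes at most points. The first part handles functionals that are nonzero in low degree. The noise is a sum of products of affine forms. It handles the remaining functionals, because they detect such a product far more often than a point evaluation does. The degree $D$ does not depend on $s$.

\subsubsection{The outer code}
We also need every nonzero combination to have $\Lambda_j\neq0$ for almost all $j$. Up to Frobenius twists, a polynomial of degree $D$ over $\F_q$ is made of monomials $x^e$ with $e\le DQ^{1-1/D}$. So it suffices that $A^{*e}$ have distance near $1$ for such $e$. For $D=2$ this is the reduction used in~\cite{Ran13}.

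Standard algebraic-geometry codes fall short here. Riemann--Roch guarantees positive rate only for divisors of degree above the genus. By the Drinfeld--Vl\u adu\c t bound~\cite{VD83} the genus is at least about $N/\sqrt Q$, which limits the distance estimate to $e<\sqrt Q$.

We avoid Riemann--Roch altogether. Our functions are products of $s$ reciprocals of torsion points of a Drinfeld module of rank $s$, and they have very few poles. To see that many of them are independent, we let a group whose order is a power of $q$ permute them. In the characteristic of $\F_q$, the translates of a function on such a group are linearly independent as soon as its values have nonzero sum, and here the sum can be computed exactly.

\subsubsection{Organization}
Section~\ref{sec:outer} constructs the outer code over $\F_Q$. Section~\ref{sec:descent} passes to $\F_q$ and proves Theorem~3. Section~\ref{sec:inner} constructs the inner code. Section~\ref{sec:main} proves Theorem~1, and Section~\ref{sec:special} works out its special cases.

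\section{Preliminaries and Notation}

Throughout, $q$ is a prime power, $s\ge2$ is an integer, $Q=q^s$, and $\Tr\colon\F_Q\to\F_q$ is the trace. For a linear code $A$, the power $A^{*0}$ is the code of constant words. We use Hoeffding's inequality: the average of $n$ independent $[0,1]$-valued variables exceeds its mean by $\tau$ or more with probability at most $\exp(-2\tau^2n)$, and likewise for falling below it.

\subsection{Function fields}

We need only basic facts; see~\cite{Sti09}. Let $\K$ be the algebraic closure of $\F_q$, and let $F$ be a Galois extension of the rational function field $\K(u)$ of degree $N$. Every place $\fp$ of $F$ has residue field $\K$. A nonzero element of $F$ has as many zeros as poles, counted with multiplicity, and for $u$ this number is $N$. The Galois group permutes the zeros of $u$ transitively, and $(gf)(\fp)=f(g^{-1}\fp)$ for each automorphism $g$.

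We also use Newton polygons. If $\nu$ is a valuation on an algebraically closed field and the lower convex hull of the points $(i,\nu(a_i))$ has a segment of slope $-\lambda$, then $\sum_i a_iX^i$ has a root of valuation $\lambda$.

\subsection{List decoding with hints}

Let $p=(p_1,\dots,p_n)$ be a tuple of probability distributions on $\F_q$. For $x\in\F_q^n$, put
\[
 \agree(p,x)\coloneqq\frac1n\sum_{i=1}^n p_i(x_i),\qquad f(p)\coloneqq\frac1n\sum_{i=1}^n\|p_i\|_2^2 .
\]

\begin{optimization}\label{opt}
Given $\alpha>1/q$, a word $r\in\F_q^n$ and a set $H\subseteq\F_q^n$, choose distributions $p_1,\dots,p_n$ to solve
\begin{align*}
 \max\quad & \agree(p,r)\\
 \text{s.t.}\quad & f(p)\le\alpha\\
 & \agree(p,h)\le\alpha\qquad\forall h\in H.
\end{align*}
\end{optimization}

We denote the optimum by $\beta^*(\alpha,r,H)$. This is \cite[Optimization~6.1]{KS26} written coordinate by coordinate. That program groups the pairs $(i,\sigma)$ by the pattern of equalities among $\sigma$, $r_i$ and the $i$-th symbols of the hints. Summing $p_i(\sigma)/n$ over each group preserves feasibility by Cauchy--Schwarz, and spreading the mass of each group evenly goes the other way. So the optima are equal.

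Let $z$ be the tuple of uniform distributions. It has $f(z)=1/q$ and $\agree(z,x)=1/q$ for every $x$. As in~\cite{KS26}, we mix with $z$ to create slack.

\section{Codes with good powers, \texorpdfstring{over $\F_Q$}{large field}}\label{sec:outer}

\begin{theorem}\label{thm:outer}
For every real $Y\ge q^{s^2}$ there are a length $N$ with $q^{-s^2}Y\le N\le Y$ and an $\F_Q$-linear code $A\subseteq\F_Q^N$ such that
\begin{enumerate}[(i)]
 \item $\dim A\ge q^{-s^2}N$;
 \item for every $e\ge0$, each nonzero word of $A^{*e}$ has at most $\dfrac{es}{q^{s-1}-1}\,N$ zero coordinates.
\end{enumerate}
\end{theorem}

Put $b=q^{s-1}$ and consider the $\F_q$-linear polynomial
\[
 \phi(X)=X+uX^{b}-X^{Q}.
\]
It defines a Drinfeld module~\cite{Dri74} of rank $s$ that is supersingular at $u=0$. Modules of this shape underlie the towers of Bassa, Beelen, Garcia and Stichtenoth~\cite{BBGS15}, and reciprocals of torsion points are the Eisenstein series of weight one~\cite{Gos80}. We will not need any results from these theories.

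The $k$-fold composition $\phi^k$ has coefficients in $\F_q[u]$, degree $Q^k$, leading coefficient $\pm1$ and derivative $1$. Its roots in a fixed algebraic closure of $\K(u)$ therefore form an $\F_q$-space $M_k$ of dimension $sk$. Let
\[
 F_k=\K(u)(M_k),\qquad \Gamma_k=\operatorname{Gal}(F_k/\K(u)),\qquad N_k=|\Gamma_k|.
\]
For $k\ge1$, the operator $\phi$ on $M_k$ satisfies $\phi^k=0$ and has the $s$-dimensional kernel $M_1$. So it has $s$ Jordan blocks, each of size $k$. In other words, $M_k$ is free of rank $s$ over $R=\F_q[T]/(T^k)$, with $T$ acting as $\phi$. A tuple $(v_1,\dots,v_s)$ is an $R$-basis exactly when the elements $\phi^{k-1}(v_i)$ form an $\F_q$-basis of $M_1$. The group $\Gamma_k$ embeds in $\Aut_R(M_k)$.

We first locate the evaluation points and the poles.

\begin{claim}\label{cl:places}
The set $\Omega$ of zeros of $u$ in $F_k$ has exactly $N_k$ elements. If $v\in M_k$ is nonzero, then every pole $\fp$ of $1/v$ is a pole of $u$, and its order is at most $e_\fp/(b-1)$, where $e_\fp=-\ord_\fp(u)$.
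\end{claim}

\begin{proof}
Let $\fp$ be a place at which $u$ is finite. Elements of $M_k$ are integral over $\K[u]$, so they are finite at $\fp$. The reduction of $\phi^k=\pm\prod_{v\in M_k}(X-v)$ at $\fp$ still has derivative $1$. Hence $v\mapsto v(\fp)$ is injective on $M_k$, and in particular $v(\fp)\ne0$ for $v\neq0$. If $g\in\Gamma_k$ fixes $\fp$, then $(gv)(\fp)=v(\fp)$ for all $v\in M_k$, so $g$ is the identity. Thus $\Gamma_k$ acts freely and transitively on $\Omega$.

Now let $\fp$ be a pole of $u$, and let $\nu=\ord_\fp/e_\fp$, so that $\nu(u)=-1$. If $x\ne0$ and $\nu(x)>1/(b-1)$, then both $ux^b$ and $x^Q$ have valuation greater than $\nu(x)$. So $\nu(\phi(x))=\nu(x)$, and by iteration $\phi^k(x)\ne0$. Every nonzero $v\in M_k$ therefore has $\nu(v)\le1/(b-1)$.
\end{proof}

\begin{claim}\label{cl:growth}
We have $N_1\le q^{s^2}$, $N_k\le N_{k+1}\le q^{s^2}N_k$, and $N_k\to\infty$.
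\end{claim}

\begin{proof}
The group $\Gamma_1$ embeds in $\mathrm{GL}_s(\F_q)$. An automorphism of $F_{k+1}$ over $F_k$ sends each $v\in M_{k+1}$ into $v+M_1$, since it fixes $\phi(v)$. It is determined by its values on $s$ module generators, so there are at most $|M_1|^s=q^{s^2}$ such automorphisms.

For the last assertion, fix a valuation $\nu$ on the algebraic closure of $\K(u)$ with $\nu(u)=-1$. The Newton polygon of $\phi(X)/X$ gives $y_1\in M_1$ with $\nu(y_1)=-1/(Q-b)>-1$. Suppose that $y_k\in M_k$ satisfies $-1<\nu(y_k)<1/(b-1)$. The Newton polygon of $\phi(X)-y_k$ is the lower hull of
\[
 (0,\nu(y_k)),\quad(1,0),\quad(b,-1),\quad(Q,0),
\]
and its first segment joins $(0,\nu(y_k))$ to $(b,-1)$. So there is $y_{k+1}\in M_{k+1}$ with $\nu(y_{k+1})=(1+\nu(y_k))/b$, that is,
\[
 \frac1{b-1}-\nu(y_{k+1})=\frac1b\Big(\frac1{b-1}-\nu(y_k)\Big).
\]
The induction continues, and these differences are positive and tend to $0$. But $\nu(y_k)$ is a fraction with denominator $e_\fp\le N_k$ for some pole $\fp$ of $u$ in $F_k$. So the $k$-th difference is at least $1/((b-1)N_k)$, which forces $N_k\to\infty$.
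\end{proof}

Fix $k\ge1$. Let $W\subseteq F_k$ be the $\K$-span of the functions
\[
 \frac1{v_1v_2\cdots v_s},\qquad v_1,\dots,v_s\in M_k\setminus\{0\},
\]
and let $\bar A\subseteq\K^\Omega$ be the code obtained by evaluating $W$ on $\Omega$. The next claim takes the place of Riemann--Roch.

\begin{claim}\label{cl:dim}
$\dim\bar A\ge q^{-s^2}N_k$.
\end{claim}

\begin{proof}
Fix a basis $w_1,\dots,w_s$ of $M_1$. Let $\mathcal B$ be the set of tuples $(v_1,\dots,v_s)$ with $\phi^{k-1}(v_i)=w_i$ for all $i$. Let $G\le\Aut_R(M_k)$ be the subgroup acting trivially on $M_1$. Every tuple in $\mathcal B$ is an $R$-basis, so $G$ acts freely and transitively on $\mathcal B$. In particular $|G|=q^{s^2(k-1)}$.

The polynomial $\phi^{k-1}(X)-w_i$ is separable, with constant coefficient $-w_i$ and linear coefficient $1$. The reciprocals of its roots therefore sum to $1/w_i$. Multiplying over $i$ gives
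\begin{equation}\label{eq:sum}
 \sum_{(v_1,\dots,v_s)\in\mathcal B}\frac1{v_1\cdots v_s}=\frac1{w_1\cdots w_s}.
\end{equation}
Fix $(v_1,\dots,v_s)\in\mathcal B$ and $\fp\in\Omega$. For $h\in G$, put $f_h=\prod_i 1/(hv_i)\in W$ and $a(h)=f_h(\fp)$. By~\eqref{eq:sum}, $\sum_{h\in G}a(h)\ne0$.

We show that the matrix $(a(gh))_{g,h\in G}$ is invertible. Its kernel is a subspace of $\K^G$ that is invariant under left translation by $G$. The order of $G$ is a power of the characteristic, so every nonzero representation of $G$ over $\K$ has a nonzero fixed vector. A nonzero kernel would therefore contain the all-ones vector, contradicting $\sum_h a(h)\neq0$.

For $g\in\Gamma_k\cap G$ we have $a(gh)=(gf_h)(\fp)=f_h(g^{-1}\fp)$. So row $g$ of the matrix lists the values of the functions $f_h$ at the point $g^{-1}\fp\in\Omega$. These rows are independent, and hence $\dim\bar A\ge|\Gamma_k\cap G|$. Finally, $\Gamma_k\cap G$ is the kernel of the action of $\Gamma_k$ on $M_1$, so its index is at most $q^{s^2}$.
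\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
By Claim~\ref{cl:growth} there is a largest $k\ge1$ with $N_k\le Y$, and $N=N_k$ is at least $q^{-s^2}Y$.

For $\fp\in\Omega$ we have $u(\fp)=0$, so $v(\fp)^Q=(v-\phi(v))(\fp)$ for all $v\in M_k$. Since $\phi$ is nilpotent on $M_k$, the map $v\mapsto v-\phi(v)$ permutes $M_k\setminus\{0\}$. Raising all coordinates to the $Q$-th power thus permutes the spanning vectors of $\bar A$, and so preserves $\bar A$. The reduced row echelon basis of $\bar A$ is unique, so it is fixed by this operation and has entries in $\F_Q$. Let $A$ be its $\F_Q$-span. Claim~\ref{cl:dim} gives (i).

A nonzero word of $A^{*e}$ is the evaluation of a nonzero linear combination of products of $es$ functions $1/v$. By Claim~\ref{cl:places}, this function has at most $\sum_\fp es\,e_\fp/(b-1)=esN/(b-1)$ poles with multiplicity, where $\fp$ runs over the poles of $u$. It has equally many zeros, which gives (ii).
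\end{proof}

\section{Codes with good powers, \texorpdfstring{over $\F_q$}{small field}}\label{sec:descent}

Let $\cP_1$ be the space of $\F_q$-affine functions $\F_Q\to\F_q$. Let $\cP_d$ be the $\F_q$-span of the products of $d$ such functions, with $\cP_0$ the constants. So $\cP_d$ is the space of polynomial \emph{functions} of degree at most $d$ on $\F_Q\cong\F_q^s$. Write $\cP_d^*$ for its dual.

Given $D\ge1$ and $a\in\F_Q^N$, define $\ev(a)\in(\cP_D^*)^N$ by $\ev(a)_j(P)=P(a_j)$. The map $\ev$ is injective but in general not linear. The next lemma says that the span of $\ev(A)$ nevertheless has large distance.

\begin{lemma}\label{lem:span}
Let $A\subseteq\F_Q^N$ be as in Theorem~\ref{thm:outer}, and let $V$ be the $\F_q$-span of $\{\ev(a):a\in A\}$. If $\Lambda=(\Lambda_1,\dots,\Lambda_N)\in V$ is nonzero, then $\Lambda_j=0$ for at most a $2qsD\,q^{-s/D}$ fraction of the indices $j$.
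\end{lemma}

\begin{proof}
Write $\Lambda=\sum_{a\in A}\lambda_a\ev(a)$ with $\lambda_a\in\F_q$. For a function $g\colon\F_Q\to\F_Q$, define $y_g\in\F_Q^N$ by $y_{g,j}=\sum_a\lambda_ag(a_j)$.

The $\F_Q$-span of $\cP_1$ has basis $1,x,x^q,\dots,x^{q^{s-1}}$. So the $\F_Q$-span of $\cP_D$ is the span of the monomials
\[
 g(x)=x^{q^{i_1}+\dots+q^{i_d}},\qquad 0\le d\le D,\quad 0\le i_1,\dots,i_d<s.
\]
Hence $\Lambda_j=0$ if and only if $y_{g,j}=0$ for all these monomials. Choose one with $y_g\ne0$. It suffices to bound the number of zeros of $y_g$.

Replacing $g$ by $g^q$ adds $1$ to each of $i_1,\dots,i_d$ modulo $s$. It also raises each entry of $y_g$ to the $q$-th power, so the zeros of $y_g$ do not move. A set of at most $D$ residues modulo $s$ has a cyclic gap of length at least $s/D$. After a shift we may therefore assume that $i_1,\dots,i_d\le s-s/D$. Then $g(x)=x^e$ with $e\le Dq^{s-s/D}$, and $y_g\in A^{*e}$. By Theorem~\ref{thm:outer}, the fraction of zeros of $y_g$ is at most
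\[
 \frac{sDq^{s-s/D}}{q^{s-1}-1}\le 2qsD\,q^{-s/D}.\qedhere
\]
\end{proof}

A variant of this argument answers the question about powers. The later sections do not depend on it.

\begin{theorem}\label{thm:powers}
For every $q$ and $t\ge1$ there are $c>0$ and arbitrarily long $\F_q$-linear codes $C$ such that $C$ has rate at least $c$ and $C^{*t}$ has relative distance at least $c$.
\end{theorem}

\begin{proof}
Choose $s$ so large that $e_0\coloneqq tq^{s-s/t+2t}$ satisfies $e_0s/(q^{s-1}-1)\le1/2$. In particular $e_0<Q-1$. Take $A$ from Theorem~\ref{thm:outer}, and let
\[
 C=\big\{(\Tr(xa_j))_{j\in[N],\,x\in\F_Q^\times}:a\in A\big\}.
\]
Its rate is at least $q^{-s^2-s}$.

For $I=(i_1,\dots,i_t)\in\{0,\dots,s-1\}^t$, put $e(I)=q^{i_1}+\dots+q^{i_t}$. Expanding the traces shows that a word $w\in C^{*t}$ has the form $w_{j,x}=\sum_Ix^{e(I)}y_{I,j}$ with $y_I\in A^{*e(I)}$. For a residue $e$ modulo $Q-1$, let $\widehat w_e$ be the sum of the $y_I$ with $e(I)\equiv e$. Then $w_{j,x}=\sum_ex^e\,\widehat w_{e,j}$, and this expansion is unique. Since $w$ has entries in $\F_q$, it follows that $\widehat w_{qe,j}=(\widehat w_{e,j})^q$.

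Suppose $w\ne0$, and choose $I$ with $\widehat w_{e(I)}\ne0$. Shifting cyclically as in Lemma~\ref{lem:span}, we may assume that all entries of $I$ lie between $2t$ and $s-s/t+2t$. Then the integer $e=e(I)$ is divisible by $q^{2t}$ and is at most $e_0$.

We check that $e(I')\equiv e$ implies $e(I')=e$. Otherwise $e(I')=e+i(Q-1)=iQ+(e-i)$ for some $1\le i<t$. In base $q$, the number $e-i<Q$ has the digit $q-1$ in positions $t,\dots,2t-1$. So $e(I')$ has digit sum greater than $t$, which is impossible for a sum of $t$ powers of $q$.

Thus $\widehat w_e\in A^{*e}$, and it has at least $N/2$ nonzero entries. For each such entry $j$, some $w_{j,x}$ is nonzero. So $w$ has relative weight at least $1/(2Q)$.
\end{proof}

\section{Random polynomials with a prescribed distribution}\label{sec:inner}

This section constructs the inner code. It matters below that $D$ is independent of $s$, and that the weight $\omega$ is independent of the target distribution.

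\begin{lemma}\label{lem:inner}
For $0<\gamma<1/2$ there is $D=O_q(\log(1/\gamma))$ such that the following holds for every $s$. To each distribution $\mu$ on $\F_q$ one can associate a random polynomial $P_\mu\in\cP_D$ with these properties.
\begin{enumerate}[(i)]
 \item For all $x\in\F_Q$ and $\sigma\in\F_q$, we have $\Pr[P_\mu(x)=\sigma]\ge\mu(\sigma)-\gamma$.
 \item For each nonzero $\Lambda\in\cP_D^*$ with $\Lambda(1)\in\{0,1\}$ there is $\omega\in[0,1]$ such that, for all $\mu$ and $\sigma$,
 \[
  \Pr[\Lambda(P_\mu)=\sigma]\le\omega\,\mu(\sigma)+(1-\omega)\|\mu\|_2^2+\gamma.
 \]
\end{enumerate}
\end{lemma}

Put $\theta=1-1/q$. A product of $D$ independent uniform elements of $\cP_1$ is nonzero at a given point with probability $\theta^D$. The next two claims show that a functional which vanishes in low degree detects such a product much more often. They are close in spirit to the rank-two argument of Austrin and Khot~\cite{AK14} and to the multiplication-based Reed--Muller test of Dinur and Guruswami~\cite{DG15}.

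\begin{claim}\label{cl:codim}
Let $d\ge1$ and let $\Lambda\in\cP_d^*$ be nonzero. The subspace
\[
 U=\{\ell\in\cP_1:\Lambda(\ell g)=0\text{ for all }g\in\cP_{d-1}\}
\]
has codimension at least $1$ in $\cP_1$. If $d\ge q$ and $\Lambda(1)=0$, it has codimension at least $2$.
\end{claim}

\begin{proof}
The products $\ell g$ span $\cP_d$, which gives the first statement. Suppose that $U$ has codimension exactly $1$, and take any $\ell\in\cP_1\setminus U$. Then $\cP_d$ is spanned by $\ell^d$ and the products $\ell'g$ with $\ell'\in U$ and $g\in\cP_{d-1}$. So $\Lambda(\ell^d)\ne0$.

If $1\notin U$, we may take $\ell=1$, and then $\Lambda(1)\neq0$. If $1\in U$, then $\Lambda$ vanishes on $\cP_{d-1}$. For $d\ge q$ this is a contradiction, because $\ell^d=\ell^{d-q+1}\in\cP_{d-1}$.
\end{proof}

\begin{claim}\label{cl:boost}
Let $D\ge d_0+q$, and let $\Lambda\in\cP_D^*$ be nonzero and vanish on $\cP_{d_0}$. For independent uniform $\ell_1,\dots,\ell_D\in\cP_1$,
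\[
 \Pr[\Lambda(\ell_1\cdots\ell_D)\ne0]\ge(1+1/q)^{d_0}\,\theta^D.
\]
\end{claim}

\begin{proof}
Define $\Lambda^{(i)}\in\cP_{D-i}^*$ by $\Lambda^{(i)}(g)=\Lambda(\ell_1\cdots\ell_i\,g)$. Condition on $\ell_1,\dots,\ell_i$ with $\Lambda^{(i)}\ne0$. By Claim~\ref{cl:codim}, $\Lambda^{(i+1)}\ne0$ with probability at least $\theta$. When $i<d_0$ we also have $\Lambda^{(i)}(1)=0$ and $D-i\ge q$, so the probability is at least $1-q^{-2}=(1+1/q)\theta$. Multiply these bounds over $0\le i<D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Let $d_0$ be the least integer with $(1+1/q)^{d_0}\ge2/\gamma^2$, and set
\[
 t=8d_0,\qquad D=qt,\qquad B=\lfloor\gamma\theta^{-D}\rfloor.
\]
Since $\theta^{-D}\ge(1+1/q)^{d_0}\ge1/\gamma$, we have $\gamma/2\le B\theta^D\le\gamma$. Choose the following objects independently:
\begin{itemize}
 \item a map $\pi=(\ell_1,\dots,\ell_t)\colon\F_Q\to\F_q^t$ with independent uniform components in $\cP_1$;
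 \item functions $\Pi_1,\dots,\Pi_B$, each a product of $D$ independent uniform elements of $\cP_1$;
 \item a function $\psi\colon\F_q^t\to\F_q$ whose values are independent samples from $\mu$;
 \item independent uniform scalars $Z_1,\dots,Z_B\in\F_q$.
\end{itemize}
Define
\[
 P_\mu=\psi\circ\pi+\sum_{k=1}^BZ_k\Pi_k.
\]
Every function on $\F_q^t$ has degree at most $t(q-1)\le D$, so $P_\mu\in\cP_D$. At a fixed $x$, the value $\psi(\pi(x))$ has distribution $\mu$, and some $\Pi_k(x)$ is nonzero with probability at most $B\theta^D\le\gamma$. This proves (i).

For (ii), put $\lambda_y=\Lambda(\mathbf 1_{\pi=y})$ for $y\in\F_q^t$. Then $\sum_y\lambda_y=\Lambda(1)$, and
\begin{equation}\label{eq:expand}
 \Lambda(P_\mu)=\sum_y\lambda_y\psi(y)+\sum_k\Lambda(\Pi_k)Z_k.
\end{equation}
We first show that, with probability at least $1-\gamma$, one of the coefficients $\lambda_y$ or $\Lambda(\Pi_k)$ is nonzero.

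\textbf{Case 1: $\Lambda$ vanishes on $\cP_{d_0}$.}
By Claim~\ref{cl:boost}, all $\Lambda(\Pi_k)$ vanish with probability at most $\exp(-B\theta^D\cdot2/\gamma^2)\le\exp(-1/\gamma)\le\gamma$.

\textbf{Case 2: $\Lambda$ is nonzero on $\cP_{d_0}$.}
Reveal $\ell_1,\dots,\ell_t$ in order. We maintain a product $g$ of $i$ of the revealed forms such that $\Lambda(g\,\cdot)$ is nonzero on $\cP_{d_0-i}$, starting from $g=1$ and $i=0$. While $i<d_0$, Claim~\ref{cl:codim} shows that the next form can be appended to $g$ with conditional probability at least $\theta\ge1/2$. So we fail to reach $i=d_0$ with probability at most
\[
 \Pr[\mathrm{Bin}(8d_0,1/2)<d_0]\le\exp(-9d_0/4)\le(1+1/q)^{-d_0}\le\gamma.
\]
If we reach it, then $\Lambda(g)\ne0$. Since $g$ is a function of $\pi$, some $\lambda_y$ is nonzero.

Now condition on $\pi$ and the $\Pi_k$, and assume that some coefficient in~\eqref{eq:expand} is nonzero. There are three possibilities.
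\begin{enumerate}[(a)]
 \item Some $\Lambda(\Pi_k)$ is nonzero. Then $\Lambda(P_\mu)$ is uniform, and equals $\sigma$ with probability $1/q\le\|\mu\|_2^2$.
 \item Two coefficients $\lambda_y,\lambda_{y'}$ are nonzero. Fix all the randomness except $\psi(y)$ and $\psi(y')$. The event $\Lambda(P_\mu)=\sigma$ then says that $\psi(y')=\rho(\psi(y))$ for a permutation $\rho$ of $\F_q$. By Cauchy--Schwarz, its probability is $\sum_\tau\mu(\tau)\mu(\rho(\tau))\le\|\mu\|_2^2$.
 \item A single $\lambda_y$ is the only nonzero coefficient. Then $\lambda_y=\Lambda(1)$, which must be $1$. So $\Lambda(P_\mu)=\psi(y)$ has distribution $\mu$.
\end{enumerate}
Let $\omega$ be the probability of (c). This event involves only $\pi$ and the $\Pi_k$, so $\omega$ does not depend on $\mu$. Adding up the cases gives (ii).
\end{proof}

\section{Johnson Bound with hints for linear codes, general case}\label{sec:main}

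\begin{theorem}\label{thm:main}
Let $1/q<\alpha<1$ and $0<\epsilon<1/2$. There is $c\ge\exp(-O_{q,\alpha}(\log^4(1/\epsilon)))$ such that the following holds for all $n\ge1/c$. Let $r\in\F_q^n$, and let $H\subseteq\F_q^n$ be a subspace of maximum agreement $\alpha$ with $\dim H\le cn$. Put $\beta^*=\beta^*(\alpha,r,H)$.
\begin{enumerate}[(i)]
 \item If $C\supseteq H$ has maximum agreement $\alpha$, and $L\subseteq C\setminus H$ has average agreement at least $\beta^*+\epsilon$ with $r$, then $|L|\le\dfrac1{2\epsilon(\alpha-1/q)}$.
 \item Some linear code $C\supseteq H$ of maximum agreement $\alpha$ has at least $q^{cn}$ codewords outside $H$ whose agreement with $r$ is at least $\beta^*-\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the upper bound]
This is the argument of~\cite{KS26}, with a rescaling in place of duality. Let $p_i$ be the distribution of the $i$-th symbol of a uniform element of $L$. Then $\agree(p,r)\ge\beta^*+\epsilon$, and $\agree(p,h)\le\alpha$ for all $h\in H$. The quantity $f(p)$ is the expected agreement of two independent elements of $L$, so $f(p)\le\alpha+1/|L|$.

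Put $\kappa=1/(|L|(\alpha-1/q))$ and $p'=z+(p-z)/\sqrt{1+\kappa}$. This is a convex combination of $p$ and $z$, so it satisfies the hint constraints. Also $f(p')=1/q+(f(p)-1/q)/(1+\kappa)\le\alpha$. Thus $p'$ is feasible, and $\agree(p',r)\le\beta^*$ gives
\[
 \epsilon\le(\beta^*-1/q)(\sqrt{1+\kappa}-1)\le\kappa/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound]
Put $\gamma=\epsilon(\alpha-1/q)/8$. Let $p^*$ be optimal for Optimization~\ref{opt}, and let $p=(1-\epsilon/2)p^*+(\epsilon/2)z$. By convexity,
\begin{equation}\label{eq:slack}
 f(p)\le\alpha-4\gamma,\qquad \agree(p,h)\le\alpha-4\gamma\quad(h\in H),\qquad \agree(p,r)\ge\beta^*-\epsilon/2.
\end{equation}

\textbf{Parameters.}
Take $D$ from Lemma~\ref{lem:inner}. Choose $s=O(D\log(qD/\gamma))=O_q(\log^2(1/\gamma))$ with $s\ge2$ and $2qsD\,q^{-s/D}\le\gamma$. Set
\[
 c=\frac{\gamma^2}{q^{2s^2+s}\ln q},\qquad Y=\frac{\gamma^2n}{Q\ln q}=q^{2s^2}cn.
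\]
This $c$ has the stated size. Since $cn\ge1$, Theorem~\ref{thm:outer} applies and gives $A\subseteq\F_Q^N$ with $N\le Y$ and $\dim A\ge q^{-2s^2}Y=cn$. Let $V$ be as in Lemma~\ref{lem:span}. As $\dim\cP_D\le Q$, we have $|V|\le q^{QN}\le\exp(\gamma^2n)$. Also $|H|\le q^{cn}\le\exp(\gamma^2n)$.

If $\Lambda=\sum_a\lambda_a\ev(a)\in V$, then $\Lambda_j(1)=\sum_a\lambda_a$ for every $j$. Call $\Lambda$ \emph{normalized} if it is nonzero and this common value is $0$ or $1$. Every nonzero element of $V$ is a scalar multiple of a normalized one.

\textbf{The code.}
For each $i\in[n]$, choose a uniform index $j_i\in[N]$ and a polynomial $P_i$ distributed as $P_{p_i}$ in Lemma~\ref{lem:inner}, all independently. Define a linear map $\Enc\colon V\to\F_q^n$ by
\[
 \Enc(\Lambda)_i=\Lambda_{j_i}(P_i),
\]
and let $C=H+\Enc(V)$. For a fixed $\Lambda$, the coordinates of $\Enc(\Lambda)$ are independent.

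\textbf{Expected agreements.}
Let $\Lambda$ be normalized and let $h\in H$. Fix $j$ with $\Lambda_j\ne0$, and let $\omega$ be the weight that Lemma~\ref{lem:inner}(ii) assigns to $\Lambda_j$. The same $\omega$ serves for every coordinate, so~\eqref{eq:slack} gives
\[
 \frac1n\sum_{i=1}^n\Pr[\Lambda_j(P_i)=h_i]\le\omega\agree(p,h)+(1-\omega)f(p)+\gamma\le\alpha-3\gamma.
\]
By Lemma~\ref{lem:span}, $\Lambda_j=0$ for at most $\gamma N$ indices $j$. Averaging over $j$,
\begin{equation}\label{eq:far}
 \E[\agree(\Enc(\Lambda),h)]\le\alpha-2\gamma.
\end{equation}
For $a\in A$, the word $\Enc(\ev(a))$ has $i$-th symbol $P_i(a_{j_i})$. By Lemma~\ref{lem:inner}(i) and $3\gamma\le\epsilon/2$,
\begin{equation}\label{eq:near}
 \E[\agree(\Enc(\ev(a)),r)]\ge\agree(p,r)-\gamma\ge\beta^*-\epsilon+2\gamma.
\end{equation}

\textbf{Conclusion.}
Each agreement in~\eqref{eq:far} and~\eqref{eq:near} moves by $2\gamma$ in the wrong direction with probability at most $\exp(-8\gamma^2n)$. There are at most $|V||H|+|A|\le2\exp(2\gamma^2n)$ of them, and $\gamma^2n\ge1$. So some outcome satisfies
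\[
 \agree(\Enc(\Lambda),h)\le\alpha\qquad\text{and}\qquad\agree(\Enc(\ev(a)),r)\ge\beta^*-\epsilon
\]
for all normalized $\Lambda$, all $h\in H$ and all $a\in A$.

Because $H$ is closed under scaling, the first inequality extends to all nonzero $\Lambda\in V$. It says that $\Enc(\Lambda)-h$ has at most $\alpha n$ zeros. Nonzero elements of $H$ have at most $\alpha n$ zeros by hypothesis. So the linear code $C$ has maximum agreement $\alpha$. Since $\alpha<1$, the same inequality shows that $\Enc$ is injective and that $\Enc(V)\cap H=\{0\}$. The words $\Enc(\ev(a))$ are therefore distinct and lie outside $H$, and there are $|A|\ge q^{cn}$ of them.
\end{proof}

\begin{remark}[Rate]
Enlarge $C$ to a maximal linear code of maximum agreement $\alpha$. Every word is then at distance less than $(1-\alpha)n$ from the code, since otherwise it could be adjoined. So the code in (ii) may be assumed to meet the Gilbert--Varshamov bound.
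\end{remark}

\begin{remark}[List size]
The nonlinear construction of~\cite{KS26} has lists of size $\exp(\Omega(\epsilon^2n))$. We do not know whether the exponent $c$ for linear codes can be made polynomial in $\epsilon$, or independent of $q$.
\end{remark}

\section{Johnson Bound with hints for linear codes, special cases}\label{sec:special}

We now compare Theorem~\ref{thm:main} with the thresholds for arbitrary codes. In each proof we may assume that $\epsilon<1/2$.

\subsection{No hints and a single hint}

\begin{corollary}\label{cor:johnson}
Let $0<\delta<1-1/q$ and $\epsilon>0$. For all large $n$, some linear code in $\F_q^n$ of relative distance at least $\delta$ has $\exp(\Omega(n))$ codewords within relative distance $J_q(\delta)+\epsilon$ of the all-ones word.
\end{corollary}

\begin{proof}
Take $\alpha=1-\delta$, $H=\{0\}$ and $r=(1,\dots,1)$. Let every $p_i$ give mass
\[
 \beta=\frac1q+\sqrt{\Big(1-\frac1q\Big)\Big(\alpha-\frac1q\Big)}=1-J_q(\delta)
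\]
to the symbol $1$ and spread the rest evenly. Then $f(p)=1/q+\frac q{q-1}(\beta-1/q)^2=\alpha$ and $\agree(p,0)\le1/q$. So $\beta^*(\alpha,r,H)\ge\beta$, and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

\begin{corollary}\label{cor:one}
Let $1/q<\alpha<1$, $\eta\in[0,1]$ and $\epsilon>0$. Let $\beta^*$ be the threshold of \cite[Theorem~4.2]{KS26} for $q$-ary codes with one hint of agreement $\eta$. For all large $n$ with $\eta n$ an integer, there are a linear code $C\subseteq\F_q^n$ of maximum agreement $\alpha$, a hint $h\in C$ and a word $r$ with $\agree(h,r)=\eta$, such that $\exp(\Omega(n))$ codewords have agreement at least $\beta^*-\epsilon$ with $r$.
\end{corollary}

\begin{proof}
Take $h=0$ and any $r$ with exactly $\eta n$ zeros. The set $\{h\}$ is already a subspace, and $\beta^*=\beta^*(\alpha,r,\{h\})$.
\end{proof}

\subsection{Multiple hints}

With several hints over a small field, passing to the span can strictly improve the threshold. So the span cannot be omitted from Theorem~\ref{thm:main}.

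\begin{example}
Let $q=2$ and $\alpha=5/8$. Repeat each of the patterns
\[
 h_1=0000,\qquad h_2=0011,\qquad h_3=0101,\qquad r=0110
\]
to length $n$. The tuple with $p_i(r_i)=\beta$ for all $i$ has agreement $1/2$ with each hint. So the hints are useless for arbitrary codes, and the threshold is the Johnson value $3/4$. The span of the hints contains $r$, so the threshold for linear codes is $\alpha=5/8$.
\end{example}

Over large fields, \cite{KS26} records only which hints agree with $r$. The \emph{profile} $(\eta_S)_{S\subseteq[m]}$ gives the fraction $\eta_S$ of coordinates at which exactly the hints in $S$ do so. By \cite[Theorem~5.2]{KS26}, the large-alphabet threshold is
\[
 \beta^*_\infty=\max\Big\{\sum_Sa_S\;:\;\sum_S\frac{a_S^2}{\eta_S}\le\alpha,\quad\sum_{S\ni j}a_S\le\alpha\ \ (j\in[m]),\quad0\le a_S\le\eta_S\Big\},
\]
where sets with $\eta_S=0$ are omitted. A profile is realizable by distinct hints exactly when $\sum_{S\supseteq\{j,k\}}\eta_S\le\alpha$ for all $j\ne k$. If these inequalities are strict, linearity gains nothing. For $m=1$ there is no condition, so the next result covers the closed formula in \cite[Theorem~2]{KS26}.

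\begin{corollary}\label{cor:large}
Let $0<\alpha<1$ and $\epsilon>0$, and suppose that $\sum_{S\supseteq\{j,k\}}\eta_S<\alpha$ for all $j\ne k$. Let $q$ be any sufficiently large prime power. For all large $n$ with every $\eta_Sn$ an integer, there are a linear code $C\subseteq\F_q^n$ of maximum agreement $\alpha$, a word $r$, and hints $h_1,\dots,h_m\in C$ with profile $\eta$, such that $\exp(\Omega(n))$ codewords have agreement at least $\beta^*_\infty-\epsilon$ with $r$.
\end{corollary}

\begin{proof}
Let $r=(1,\dots,1)$, and split $[n]$ into blocks $U_S$ of size $\eta_Sn$. For $i\in U_S$, set $h_{j,i}=1$ if $j\in S$, and otherwise choose $h_{j,i}$ independently and uniformly from $\F_q\setminus\{1\}$. These hints have profile $\eta$. Let $H$ be their span.

For a nonzero $\lambda\in\F_q^m$ with support $J$, put $h_\lambda=\sum_j\lambda_jh_j$. On the blocks with $S\supseteq J$, this word is constant and equal to $\sum_j\lambda_j$. At any other coordinate it lies in $\{0,1\}$ with probability at most $2/(q-1)$. Put $\kappa=3/(q-1)$. By Hoeffding's inequality, for large $n$ we can fix the hints so that, for every $\lambda\neq0$, at most $\kappa n$ of these other coordinates lie in $\{0,1\}$.

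The fraction of zeros of $h_\lambda$ is then at most $\kappa$ if $|J|=1$, and at most $\kappa+\sum_{S\supseteq J}\eta_S$ if $|J|\ge2$. So $H$ has maximum agreement $\alpha$ when $q$ is large.

Let $(a_S)$ attain $\beta^*_\infty$. For $i\in U_S$, let $p_i$ output the symbol $1$ with probability $x_S=(1-\epsilon/2)a_S/\eta_S$, and a uniform symbol otherwise. Then $\|p_i\|_2^2\le x_S^2+1/q$, and so
\[
 f(p)\le(1-\epsilon/2)\alpha+\frac1q,\qquad
 \agree(p,h_\lambda)\le\sum_{S\supseteq J}\eta_Sx_S+\kappa+\frac1q\le(1-\epsilon/2)\alpha+\kappa+\frac1q.
\]
Also $\agree(p,0)\le1/q$. For large $q$ the tuple $p$ is therefore feasible, and
\[
 \beta^*(\alpha,r,H)\ge\agree(p,r)\ge\beta^*_\infty-\epsilon/2.
\]
Apply Theorem~\ref{thm:main}(ii) with $\epsilon/2$ in place of $\epsilon$.
\end{proof}

\end{document}
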